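# SINGULAR POINTS OF SYMPLECTIC HOMOLOGY PROJECTIVE PLANES

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study symplectic four-orbifolds with second Betti number one and arbitrary isolated quotient singularities. When the smooth locus has trivial first homology, we prove the sharp bound of four singular points. When it is simply connected, we prove the Montgomery–Yang bound of three, except possibly when an $E_8$ point occurs together with a point from an explicit list.

## 1. Introduction

The subject of this paper is the number of singular points of a small symplectic orbifold. Let $X$ be a closed, connected, symplectic four-orbifold with isolated singular points $x_1,\dots,x_n$. Near $x_i$ it is modeled on $\mathbb C^2/G_i$, where $G_i\subset U(2)$ acts freely on $S^3$. Let $X^\circ$ be the smooth locus. We call $X$ a *symplectic homology projective plane* if

$$b_2(X)=1\qquad\text{and}\qquad H_1(X^\circ;\mathbb Z)=0 .$$

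A singular point is cyclic, dihedral, tetrahedral, octahedral or icosahedral, according to the image of its group in $PU(2)$. The rational double point $E_8$ is icosahedral.

**Theorem 1.** *A symplectic homology projective plane has at most four singular points. If it has four, one of them is icosahedral.*

The bound is attained by quotients of $\mathbb{CP}^2$ for which $\pi_1(X^\circ)$ is the alternating group of order $60$ (Section 10).

For projective surfaces, the bound of four follows from the orbifold Bogomolov–Miyaoka–Yau inequality and its extension by Keel and McKernan [14]. Kollár conjectured that this inequality has a counterpart in differential topology, which would give a bound of five ([15], Conjecture 2). He also conjectured that a projective $X$ with $X^\circ$ simply connected has at most three singular points. This algebraic Montgomery–Yang problem was solved by Hwang and Keum [9] when some point is not cyclic, and by Jo, Park and Park [12] in general. The argument of [9] starts from the Bogomolov–Miyaoka–Yau inequality, which is not known for symplectic orbifolds. Jo and Park treat symplectic orbifolds with rational double points in [10], where they pose the *symplectic Montgomery–Yang problem* (Question 1.9): does the bound of three hold for all quotient singularities?

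**Theorem 2.** *If $X^\circ$ is simply connected, then $X$ has at most three singular points which are not of type $E_8$.*

Points of type $E_8$ are invisible to line bundles, and need a different argument. The minimal resolution graph of a non-cyclic point is a star with three branches.

**Definition 1.0.1.** *A singular point is* minimal *if it is cyclic, or if its central curve has square at most $-3$. It is* intermediate *if its central curve has square $-2$ and meets a curve of square at most $-3$.*

The graph of any other point contains the Dynkin diagram $D_4$. In Brieskorn's notation [2], the intermediate points are one dihedral family and the eleven types $T_3$, $T_5$, $O_5$, $O_7$, $O_{11}$, $I_{11}$, $I_{13}$, $I_{17}$, $I_{19}$, $I_{23}$, $I_{29}$.

**Theorem 3.** *Suppose that $X^\circ$ is simply connected. Then $X$ has at most three singular points, unless it has exactly four, of which one is of type $E_8$ and another is intermediate.*

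**Remark 1.0.2.** *We have not excluded the last possibility. To that extent the symplectic Montgomery–Yang problem remains open.*

Our argument has parallels with the method of Mrowka, Ozsváth and Yu [20]. They express gauge-theoretic dimensions as Riemann–Roch numbers of line bundles over a surface with quotient singularities, and move these bundles to a resolution without changing the numbers. We do both things for $X$ with its orientation *reversed*, where the intersection form is negative definite. There, arguments of Fintushel and Stern [6] and of Fukumoto and Furuta [7] restrict the signs of the dimensions. For cyclic groups this suffices, and most of the paper concerns the non-abelian ones. Reversing the orientation and filling the links by definite manifolds was applied to the algebraic problem in [11]. Our lattice argument rests on a theorem of Scaduto [21]; related embeddings in $E_8\oplus\mathbb Z^N$ appear in Caudell's work on lens space surgeries [3].

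The plan is the following. Section 2 describes the orbifold line bundles over $X$, and Section 3 derives a dimension formula. Section 4 gives the two sign restrictions, one of which requires a moduli space to be compact. Sections 5 and 6 deal with the failure of compactness at dihedral and icosahedral points, and prove Theorem 2. Section 7 uses the symplectic resolution to prove Theorem 1. Section 8 constructs a resolution for the opposite orientation, and Section 9 studies its lattice, proving Theorem 3. Section 10 contains examples.

## 2. Orbifolds and Line Bundles

For a local group $G$, write $a$ for the order of its abelianization and $c$ for the order of its commutator subgroup, so that $|G|=ac$. Let $-b$ be the square of the central curve. We use the following data from Brieskorn's classification ([2]; see Table 1 of [9]).

| Type | $a$ | $c$ | |
|---|---|---|---|
| cyclic | $\vert G\vert$ | $1$ | |
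| dihedral | $4d$ | $q$ | branches $2,\ 2,\ q/q_1$; $\ d=(b-1)q-q_1$, $\ 0<q_1<q$ |
| $T_m$ | $3m$ | $8$ | $T_1=E_6$ |
| $O_m$ | $2m$ | $24$ | $O_1=E_7$ |
| $I_m$ | $m$ | $120$ | $I_1=E_8$; $\ \gcd(m,30)=1$, $\ m>30(b-2)$ |

The group $I_m$ is the product of the binary icosahedral group with $\mathbb Z/m$. Only $E_8$ has $a=1$. We let $n_0$ be the number of singular points not of type $E_8$, and put $\alpha=\prod a_i$.

A line bundle over $X^\circ$ is flat on each end, so it extends uniquely as an orbifold line bundle. The group $G_i$ acts on the fiber over $x_i$ by a character, called the *isotropy*.

**Lemma 2.0.1.** *The group of orbifold line bundles over $X$ is infinite cyclic. A generator $L$ has $c_1(L)^2=1/\alpha$, and its isotropy at $x_i$ has order $a_i$. The $a_i$ are pairwise relatively prime.*

**Proof.** Let $X_0$ be the complement of small open cones about the singular points. Since $H_1(X_0)=0$, we have $H^2(X_0)\cong\mathbb Z$ and an exact sequence

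$$0\to H^2(X_0,\partial X_0)\to H^2(X_0)\to\bigoplus_i \operatorname{Hom}(G_i,S^1)\to 0 .$$

So the last group is cyclic of order $\alpha$, generated by the restriction of $L$, and $\alpha c_1(L)$ generates the first. Duality gives $\alpha c_1(L)^2=\pm1$. The sign is positive because $X$ is symplectic. □

In particular, there is at most one dihedral point.

## 3. The Dimension Formula

Fix a compatible almost-complex structure and metric, with canonical bundle $K$. For an orbifold line bundle $E$, let $\chi(E)$ be the complex index of the Dirac operator

$$(\Omega^{0,0}\oplus\Omega^{0,2})(E)\to\Omega^{0,1}(E).$$

Conjugation of spinors gives $\chi(K\otimes E)=\chi(E^{-1})$. Let $\operatorname{ind}^\pm(E)$ be the complex index of

$$d_A^*\oplus d_A^\pm\colon\Omega^1(E)\to\Omega^0(E)\oplus\Omega^\pm(E).$$

These last two indices are defined over any closed oriented four-orbifold. Let $n(E)$ be the number of points at which $E$ has non-trivial isotropy.

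**Proposition 3.0.1.** *The trivial bundle has $\chi=1$, and for every $E$,*

$$\operatorname{ind}^-(E)=\chi(E)+\chi(E^{-1})+n(E)-3. \tag{1}$$

**Proof.** The adjoint of $d_A^*\oplus d_A^+$ has the symbol of the Dirac operator twisted by $(S^+)^*\otimes E=E\oplus(K\otimes E)$. Hence

$$\operatorname{ind}^+(E)=-\chi(E)-\chi(E^{-1}).$$

For the trivial bundle the left side is $b_1-1-b^+=-2$, which proves the first claim.

The Hodge star splits the twisted de Rham operator from odd to even forms into two parts, with indices $\operatorname{ind}^\pm(E)$. So $-\operatorname{ind}^+(E)-\operatorname{ind}^-(E)$ is the index of the operator from even to odd forms. By Kawasaki's theorem [13], this is the integral of the Euler form plus

$$\sum_i\frac1{|G_i|}\sum_{1\neq g\in G_i}\rho_i(g),$$

where $\rho_i$ is the isotropy. The total is $3$ when $E$ is trivial, and each non-trivial $\rho_i$ lowers it by one. Thus $\operatorname{ind}^+(E)+\operatorname{ind}^-(E)=n(E)-3$. □

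## 4. Reducibles

The two results of this section are versions of those in [7] and [6]. Both follow from one observation. It applies to the Seiberg–Witten equations and to the self-duality equations, with the usual Sobolev completions and slices [5].

**Lemma 4.0.1.** *Suppose that the moduli space is compact, and that all solutions have trivial stabilizer except for one gauge orbit with stabilizer $S^1$. Suppose that at this orbit the deformation and obstruction spaces are $\mathbb C^u$ and $\mathbb C^v$, with the scalar action. Suppose also that the standard inclusion $S^1\subset SO(3)$ extends to a homomorphism on the gauge group. Then $u\le v$.*

**Proof.** Assume $u>v$. In an equivariant Kuranishi chart about the reducible, use a cut-off function to make the $\mathbb C^v$-component of the equations a surjective complex linear map near the origin. The solutions there form a cone on $\mathbb{CP}^{u-v-1}$.

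Cover the rest of the moduli space by finitely many charts, and in each add a small generic perturbation with finite-dimensional range, to achieve transversality. Compactness persists because Fredholm maps are locally proper. Removing the tip of the cone leaves a compact manifold with boundary $\mathbb{CP}^{u-v-1}$.

The homomorphism to $SO(3)$ defines a three-plane bundle over this manifold, whose restriction to the boundary is $\mathbb R\oplus\mathcal O(\pm1)$. Then $w_2^{u-v-1}$ is non-zero on the fundamental class of the boundary, which is impossible. □

For a closed $\mathrm{Spin}^c$ four-orbifold $Z$ with isolated singularities, let $\varepsilon(Z)$ be minus the complex index of its Dirac operator.

**Proposition 4.0.2.** *If $Z$ is connected and $b_1(Z)=b^+(Z)=0$, then $\varepsilon(Z)\ge0$. In particular, $\chi(E)\geq0$ for every orbifold line bundle $E$ over $X$.*

**Proof.** The Seiberg–Witten moduli space is compact, as the Weitzenböck bound and the elliptic estimates hold in uniformizing charts. It contains exactly one reducible. The deformation and obstruction spaces there are the kernel and cokernel of the Dirac operator. Apply the lemma, evaluating gauge transformations at a smooth point.

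Reversing the orientation interchanges the two spinor bundles. So $\chi(E)=\varepsilon(\overline X)$ for the corresponding $\mathrm{Spin}^c$ structure on the reversed orbifold $\overline X$. □

**Proposition 4.0.3.** *Let $Z$ be a closed, connected, oriented four-orbifold with isolated singularities, with $H_1(Z^\circ)=0$, $b^+(Z)=1$ and $b^-(Z)=0$. Let $E$ be a non-trivial orbifold line bundle. If the moduli space of self-dual connections on the $SO(3)$ bundle $\mathbb R\oplus E$ is compact, then $\operatorname{ind}^-(E)\le0$.*

**Proof.** We divide by the full automorphism group of the bundle. The axis of a non-trivial parallel automorphism is a real line bundle, which is trivial because $H^1(Z^\circ;\mathbb Z/2)=0$. So a connection with non-trivial stabilizer preserves a splitting $\mathbb R\oplus E_1$. Comparing Pontryagin numbers gives $E_1\cong E^{\pm1}$, since the line bundles form an infinite cyclic group.

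As $b_1=b^-=0$, the bundle $E$ has exactly one self-dual connection up to gauge. It is not flat, so its stabilizer in $SO(3)$ is a circle. The summand $\mathbb R$ contributes neither deformations nor obstructions. The summand $E$ has weight one and gives $u-v=\operatorname{ind}^-(E)$. Now apply the lemma. □

## 5. Dihedral Points

An instanton can concentrate at $x_i$ with as little as $1/|G_i|$ units of energy. For a dihedral point this can be far smaller than $1/\alpha$. We avoid the difficulty by using the second Seifert fibration of the link, whose base is $\mathbb{RP}^2$.

**Proposition 5.0.1.** *Suppose that $X$ has a dihedral point, with $a=4d$. Its neighborhood can be replaced by an orbifold rational homology ball whose only singular point is cyclic of order $d$ (a smooth point if $d=1$). The resulting orbifold $X'$ has the following properties:*

1. *$\pi_1(X'^\circ)$ is a quotient of $\pi_1(X^\circ)$;*
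2. *$L^2$ extends to an orbifold line bundle $L'$ over $X'$, with faithful isotropy at the new point;*
3. *$\operatorname{ind}^-(L')=\operatorname{ind}^-(L^2)$.*

**Proof.** The group $G$ maps onto a dihedral group of order $2q$, with kernel the scalars of order dividing $2d$. Since $G$ has cyclic abelianization, $q$ is odd. Choose coordinates in which the diagonal matrices form a subgroup $G_0$ of index two. Then $G$ normalizes the circle

$$T=\{\operatorname{diag}(\zeta,\zeta^{-1})\},$$

and elements outside $G_0$ invert it. We have $G\cap T=\{\pm1\}\times[G,G]$. So $H=G/(G\cap T)$ is cyclic of order $2d$, and the isotropy of $L^2$ is a faithful character $\psi$ of $H$.

Let $D$ be the disk bundle associated to

$$S^3/(G\cap T)\to S^3/T=S^2,$$

oriented so that its boundary has the orientation of the link. The action of $T$ is conjugate to the Hopf action by an orientation-reversing map, so $D$ has Euler number $+2q$.

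The group $H$ acts on $D$, freely on the boundary. The image of $G_0$ acts on $S^2$ as the rotation group of order $d$. The other elements interchange its two poles. They have no fixed point on $S^2$, for they would reflect the circle over such a point, and $G$ acts freely on $S^3$. Thus $D/H$ has the stated singularity and retracts onto $\mathbb{RP}^2$. Its orbifold fundamental group is $H$, onto which $G$ surjects, and $\psi$ defines a flat line bundle over it. This proves (1) and (2).

By excision, the difference of the two indices in (3) is unchanged if we replace the rest of $X$ by a reversed cone $\overline{B^4/G}$ carrying the flat bundle $\psi$. The two closed orbifolds so obtained are the quotients by $H$ of

$$S^4/(G\cap T)\qquad\text{and}\qquad D\cup\overline{B^4/(G\cap T)} .$$

For each, the index is computed from the $\psi$-isotypic parts of $H^1$, $H^0$ and the anti-self-dual part of $H^2$. All of these vanish, since $\psi$ is non-trivial and $D$ is positive definite. □

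We fix the following notation. If $X$ has a dihedral point with $q\ge4\alpha/a$, put $k=2$ and let $(X',L')$ be as in the proposition. Otherwise put $k=1$ and $(X',L')=(X,L)$. Set $\alpha'=\alpha/k^2$. In both cases $c_1(L')^2=1/\alpha'$, and the isotropies of $L'$ have pairwise relatively prime orders with product $\alpha'$. Let $\mathcal M$ be the moduli space of self-dual connections on $\mathbb R\oplus L'$.

**Corollary 5.0.2.** *If $\mathcal M$ is compact, then $n_0\le3$. If moreover $n_0=3$, then $\chi(L^k)=\chi(L^{-k})=0$.*

**Proof.** We have $n(L^k)=n_0$; when $k=2$ this holds because one $a_i$ is divisible by four and the others are odd. Combine Equation 1 with Propositions 4.0.2, 4.0.3 and 5.0.1. □

## 6. Compactness

Define the *energy* of a self-dual connection on an $SO(3)$ bundle $V$ to be $p_1(V)/4$. Connections in $\mathcal M$ have energy $1/(4\alpha')<1$, so they cannot concentrate at smooth points.

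Uhlenbeck's theorem, applied in uniformizing charts ([5], [6]), then reads as follows. A sequence in $\mathcal M$ has a subsequence converging away from the singular points to a self-dual connection on an orbifold bundle, of energy

$$\frac1{4\alpha'}-\sum_i\frac{\ell_i}{|G_i|},\qquad \ell_i\in\mathbb Z_{\ge0}. \tag{2}$$

The isotropy representation is unchanged where $\ell_i=0$, and the subsequence converges in $\mathcal M$ if all $\ell_i$ vanish.

For a singular point of $X'$, let $s=\alpha'/a$. Call the point *unstable* if $c\ge4s$. By Equation 2, only unstable points can have $\ell_i>0$. Cyclic points are never unstable, and by construction no dihedral point of $X'$ is unstable.

**Lemma 6.0.1.** *Suppose that $X'$ has just one unstable point, of type $I_m$, and that it satisfies*

$$s>1\qquad\text{and}\qquad 2(30-s)<m\gcd(s,60). \tag{3}$$

*If $X^\circ$ is simply connected, then $\mathcal M$ is compact.*

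**Proof.** Let $M$ be the least common multiple of the orders of the images of the isotropy representations of an $SO(3)$ bundle $V$. The class $Mp_1(V)$ vanishes in each $H^4(BG_i;\mathbb Z)$, so it comes from cohomology relative to the cones. Hence $p_1(V)\in\frac1M\mathbb Z$.

Apply this to a limit with $\ell>0$. If its isotropy at the unstable point is abelian, then $M$ divides $sm$. Its energy is less than $1/(4sm)$, so it is zero.

Otherwise the binary icosahedral factor maps onto an icosahedral subgroup of $SO(3)$. This subgroup has trivial centralizer, so $\mathbb Z/m$ acts trivially and $M$ divides $60s/\gcd(s,60)$. By Equations 2 and 3, the energy is at most

$$\frac{30-s}{120\,sm}<\frac{\gcd(s,60)}{240\,s},$$

and again it is zero.

So the limit is flat, hence trivial by Proposition 5.0.1(1). But $s>1$, so it has non-trivial isotropy at some other point. □

**Lemma 6.0.2.** *Suppose that $n_0\ge4$. Then $n_0=4$, and $X'$ has exactly one unstable point. It is of type $I_m$ with $m\ge7$, and one of the following holds:*

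1. *$k=1$, and the other three points not of type $E_8$ have $a=2,3,5$;*
2. *$k=2$, $s\in\{15,21,30\}$, and the graph of the dihedral point of $X$ contains $D_4$.*

**Proof.** By Corollary 5.0.2, there is an unstable point.

If $k=1$, every point has $s\ge2\cdot3\cdot5$, and an $E_8$ point has $s\geq210$. An unstable point has $c\le120$. So it has $c=120$ and $s=30$, which is case (1).

If $k=2$, every point has $s\ge15$, and an $E_8$ point has $s\geq105$. An unstable point is therefore of type $I_m$ with $m>1$. Its $s\le30$ is the product of $d$ with $n_0-2$ odd numbers greater than one, all these factors being pairwise relatively prime. Hence $n_0=4$, $d\le2$ and $s\in\{15,21,30\}$. Since $q\ge4\cdot105$, the equation $d=(b-1)q-q_1$ forces $b=2$ and $q/q_1<2$. So the central curve and its three neighbors have square $-2$.

In either case, a second unstable point would have $s$ divisible by $m$. This leaves only $m=7$ for both points, contradicting Lemma 2.0.1. □

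**Proof of Theorem 2.** Suppose that $n_0\ge4$. Inequality 3 holds for $s\in\{15,21,30\}$ and $m\ge7$. So $\mathcal M$ is compact by the two lemmas, contradicting Corollary 5.0.2. □

We record one more case for use in Section 9.

**Lemma 6.0.3.** *Suppose that $X^\circ$ is simply connected, and that the singular points of $X$ are one $E_8$ point and three minimal points. Then $\chi(L^k)=\chi(L^{-k})=0$.*

**Proof.** It suffices to show that $\mathcal M$ is compact. If $k=2$, minimality gives $d>q\ge60$. Then every non-cyclic point of $X'$ has $s>30$, and none is unstable.

Let $k=1$. Tetrahedral points have $s\ge6$ and octahedral points have $s\geq15$, so neither kind is unstable. The $E_8$ point has $s=\alpha\ge30$. If it is unstable then $s=30$, there is no other icosahedral point, and Lemma 6.0.1 applies.

Finally, a minimal icosahedral point has $m\ge31$, so no other point is unstable in its presence. If it is unstable itself, then $s\le30$ is a product of two relatively prime numbers greater than one. Thus $s\ge6$ and $\gcd(s,60)\ge2$, and Inequality 3 holds. □

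## 7. The Symplectic Resolution

**Proposition 7.0.1.** *If $X$ has an $E_8$ point, then the graph of no other singular point contains $D_4$. In particular, $X$ has at most one $E_8$ point.*

**Proof.** Let $\widetilde X$ be the minimal symplectic resolution [4], with canonical class $\widetilde K$. It has $b_1=0$ and $b^+=1$. Suppose that it contains disjoint configurations $E_8$ and $D_4$ of symplectic $(-2)$-spheres. The reflection in the class $v$ of any of these spheres is induced by a diffeomorphism fixing $\widetilde K$. It therefore permutes the classes of symplectic exceptional spheres, as these are exactly the classes $E$ of smooth $(-1)$-spheres with $\widetilde K\cdot E=-1$ [16].

Suppose first that $\widetilde X$ is not rational. It is not ruled either, so the exceptional classes $E_1,\dots,E_r$ are pairwise orthogonal [19]. It follows that each $v$ is either of the form $E_i-E_j$ or orthogonal to all the $E_i$. A connected diagram uses only one of these two kinds, and the first kind gives only root systems of type $A$. So both configurations lie in the homology of the minimal model, which then has $b^-\ge12$. But the canonical class of the minimal model has square $9-b^-$, and this is non-negative by Liu's theorem [18].

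Suppose next that $\widetilde X=\mathbb{CP}^2\#r\overline{\mathbb{CP}}{}^2$. We may take $\widetilde K=-3H+\sum E_i$ by [16]. The classes $H-E_1-E_2-E_3$ and $E_i-E_{i+1}$ are the simple roots of a Coxeter group whose diagram is a tree with one trivalent vertex. By Li and Wu ([17], Section 4), every class of a smooth $(-2)$-sphere orthogonal to $\widetilde K$ is a root of this group. Our twelve reflections generate a finite subgroup, which by a theorem of Tits [1] is conjugate into a finite standard parabolic subgroup. The diagram of the latter has at most one component not of type $A$, and the root system of this component must contain $E_8\oplus D_4$. No irreducible root system of type $D$ or $E$ does. □

**Proof of Theorem 1.** If $n_0\le3$, the theorem follows from Proposition 7.0.1. Otherwise Lemma 6.0.2 gives $n_0=4$ and a point of type $I_m$ with $m\ge7$, and we must show that there is no $E_8$ point. Suppose there is one. By Proposition 7.0.1 we are in case (1) of that lemma. The points with $a=2,3,5$ are cyclic, since the only alternatives are $E_7$ and $E_6$.

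Write $K=L^\kappa$. We claim that $\kappa\equiv\pm1\pmod m$. As $\mathcal M$ is not compact, some sequence in it concentrates at the $I_m$ point. The total energy is $1/(120m)$, which is one unit in the uniformizing chart. Rescale about points of maximal curvature. These stay at bounded rescaled distance from the origin, for otherwise their translates under the group would give further bubbles. So we may rescale about the origin, and the limit is an instanton of charge one on $\mathbb R^4$. The curvature of such an instanton is an isomorphism from $\Lambda^+$ to the adjoint bundle at every point. Far along the sequence, the curvature at the origin is therefore an isomorphism of representations from $\Lambda^+=\mathbb R\oplus K$ to $\mathbb R\oplus L$. This proves the claim.

The relation $\widetilde K^2=9-b^-(\widetilde X)$ and the adjunction formula give $K^2=9+\sum\delta_i$, where $\delta_i$ depends only on the type of $x_i$:

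| Type | $\frac12(1,1)$ | $\frac13(1,1)$ | $\frac13(1,2)$ | $\frac15(1,1)$ | $\frac15(1,2)$ | $\frac15(1,4)$ | $E_8$ |
|---|---|---|---|---|---|---|---|
| $30\delta$ | $-30$ | $-20$ | $-60$ | $24$ | $-48$ | $-120$ | $-240$ |

Compare $X$ with $\mathbb{CP}^2/I_m$, which has the same icosahedral point and three cyclic points of orders $2,3,5$. The quotient map has degree $120m$ and is ramified to order $2m$ along the line at infinity. So this surface has $K^2=(m+1)^2/(30m)$. For $X$ we have $K^2=\kappa^2/(30m)$, and thus

$$\kappa^2=(m+1)^2+m(\Delta-240),$$

where $\Delta$ is an even integer with $|\Delta|\le184$. In particular $\kappa^2<(m-1)^2$, so the claim gives $\kappa^2=1$. Then $m=238-\Delta$ is even, a contradiction. □

## 8. Resolving with the Opposite Orientation

In [20], Section 11, each orbifold line bundle near a cyclic point is matched with a line bundle on the resolution having the same cohomology. We need the corresponding statement about indices for $\overline X$.

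Suppose that two closed $\mathrm{Spin}^c$ orbifolds have singular points with opposite links, on which their $\mathrm{Spin}^c$ structures agree. Remove the cones and glue. By excision, $\varepsilon$ is additive under this operation. Indeed the correction term is an index over $S^4/G$, which vanishes by positivity of the scalar curvature.

On a negative definite manifold we use minus the intersection form as inner product, and describe a $\mathrm{Spin}^c$ structure by the rational homology class $y$ dual to $c_1/2$.

8.1. **The filling.** Consider a minimal point, with link $Y$. Each vertex $v$ of its resolution graph has weight $-b_v$, with $b_v$ at least the valence $\operatorname{val}(v)$. Adjoin a vertex $\infty$, and join it to each $v$ by $b_v-\operatorname{val}(v)$ new edges, called *legs*. Choose one leg and direct it away from $\infty$. Direct the edges of the resolution graph away from the foot of that leg, and the other legs towards $\infty$.

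Blow up $\mathbb C^2$ once for each edge $w$, obtaining a class $E_w$. For the chosen leg, blow up the origin. For an edge leaving $v$, blow up a general point on the curve belonging to the edge entering $v$. The proper transforms, of classes

$$C_v=E_{\text{in}}-\sum E_{\text{out}},$$

have a neighborhood $R$ diffeomorphic to the resolution of the singular point. Add a point at infinity to obtain a connected sum $Z$ of copies of $\overline{\mathbb{CP}}{}^2$, and let

$$N=Z-\operatorname{int}R .$$

The $C_v$ are part of a basis of $H_2(Z)$, so $H_1(N)=0$. They generate the lattice of cuts in the graph, so $\Lambda=H_2(N)$ is the lattice of cycles. In particular $\Lambda$ has no vector of length one.

For a leg $p$, let $x_p\in\Lambda$ be the cycle which leaves $\infty$ by the chosen leg and returns by $p$; for the chosen leg put $x_p=0$. The set $A=\{x_p\}$ generates $\Lambda$. For distinct legs $p,q,r$,

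$$(x_p-x_r)\cdot(x_q-x_r)=1+\operatorname{dist}(\text{foot of }r,\ \mu), \tag{4}$$

where $\mu$ is the median in the resolution graph of the three feet.

Let $\widehat N$ and $\widehat R$ be the closed orbifolds obtained by coning off the boundaries.

**Lemma 8.1.1.** *A $\mathrm{Spin}^c$ structure on $Z$ whose class $y$ has all coordinates $\pm\frac12$ gives $\varepsilon(\widehat N)=0$. Every $\mathrm{Spin}^c$ structure on $Y$ is the restriction of one of these.*

**Proof.** We have $0=\varepsilon(Z)=\varepsilon(\widehat N)+\varepsilon(\widehat R)$, and both terms are non-negative by Proposition 4.0.2.

The second statement is a known property of graph lattices (compare [8]). Extend the given structure over $Z$ with $|y|$ as small as possible, and direct each edge $w$ according to the sign of $y_w$. Every edge of a directed graph lies in a directed cycle or a directed cut. Subtracting that cycle or cut from $y$ preserves the restriction to $Y$. It lowers $|y|^2$ by the sum of $2|y_w|-1$ over its edges. Hence every $|y_w|$ is $\frac12$. □

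The canonical structure of the blown-up plane has $y=-\frac12\sum E_w$, and restricts to the canonical structure on $Y$. The lemma applies to $y+x$ for every $x\in A$.

8.2. **The height function.** Suppose now that the singular points of $X$ are three minimal points and one $E_8$ point. Let

$$W=\overline{X_0}\cup N_1\cup N_2\cup N_3 .$$

This is a negative definite manifold with $H_1(W)=0$. Its boundary is the Poincaré sphere, oriented as the boundary of the negative $E_8$ plumbing. Let $\Gamma=H_2(W)$ and $\Lambda=\Lambda_1\oplus\Lambda_2\oplus\Lambda_3$. Restricting Poincaré duals to $X_0$ gives an exact sequence

$$0\to\Lambda\to\Gamma\xrightarrow{\ \lambda\ }\mathbb Z\to0,$$

in which $1\in\mathbb Z$ stands for $L$.

Cone off $\partial W$ to obtain $\widehat W$. For a $\mathrm{Spin}^c$ structure $y$, define the *height* $h(y)=\varepsilon(\widehat W)$. The index theorem gives

$$h(y)=\frac{|y|^2}2-\frac{\operatorname{rank}\Gamma}8+1 . \tag{5}$$

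The last term is the contribution of the cone. To evaluate it, replace $W$ by the $E_8$ plumbing with $y=0$. Then $\varepsilon=0$, because resolving a rational singularity of a projective surface preserves its holomorphic Euler characteristic.

Let $y_0$ be obtained by gluing the canonical structures. By additivity,

$$h(y)=\chi(L^{\lambda(y-y_0)})+\sum_i\varepsilon(\widehat N_i).$$

Lemma 8.1.1 and Proposition 3.0.1 now give the following.

**Proposition 8.2.1.** *For each integer $t$, some $y$ with $\lambda(y-y_0)=t$ has height $\chi(L^t)$. Every point of*

$$\Pi=y_0+A_1+A_2+A_3$$

*has height one.*

## 9. The Lattice

We use the following theorem of Scaduto [21]: *a smooth, compact, negative definite four-manifold with no $2$-torsion in its homology, whose boundary is that of the negative $E_8$ plumbing, has intersection lattice $\mathbb Z^N$ or $E_8\oplus\mathbb Z^N$.* It applies to $W$.

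**Proposition 9.0.1.** *Suppose that the singular points of $X$ are three minimal points and one $E_8$ point, and let $k\in\{1,2\}$. Then $\chi(L^k)$ and $\chi(L^{-k})$ do not both vanish.*

**Proof.** Suppose that they do. By Proposition 8.2.1, there are points $y_\pm$ of height zero with $\lambda(y_+-y_-)=2k$. In a diagonal lattice, Equation 5 gives $h\ge1$. So $\Gamma=E_8\oplus\mathbb Z^N$. The $\mathrm{Spin}^c$ structures are the points $y=(v,z)$ with $v\in E_8$ and $z\in(\mathbb Z+\frac12)^N$, and

$$h(v,z)=\frac{|v|^2}2+\frac12\sum_j\Big(z_j^2-\frac14\Big).$$

A point of height one is of one of two kinds. Either $v$ is a root and all $z_j=\pm\frac12$, in which case we call it a *root point*; or $v=0$, one $z_j$ is $\pm\frac32$, and the others are $\pm\frac12$.

Let $\pi$ be the projection to $E_8$. Since $y_+-y_-\in\mathbb Z^N$, the group $\lambda(\mathbb Z^N)$ contains $4$. This has two consequences.

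(a) *The index of $\pi(\Lambda)$ in $E_8$ divides four*, since $E_8/\pi(\Lambda)\cong\mathbb Z/\lambda(\mathbb Z^N)$.

(b) *At most one $\Lambda_i$ lies in $E_8$.* For such an $i$, the dual of any element of $\mathbb Z^N$ restricts to zero on $N_i$. So $L^4$ is trivial on the link, and $a_i$ divides four.

Let $J_i$ be the set of coordinates of $\mathbb Z^N$ which do not vanish on $\Lambda_i$. Write the points of $\Pi$ as $y(x_1,x_2,x_3)$, with $x_i\in A_i$. The rest of the proof has four steps.

*Step 1: Some point of $\Pi$ is not a root point.* Otherwise $\pi(\Pi)$ lies on a sphere. A parallelogram inscribed in a sphere is a rectangle, so the $\pi(\Lambda_i)$ are mutually orthogonal. Each $z_j$ takes at most two values on $\Pi$, so the $J_i$ are disjoint. Thus the spaces

$$(\pi(\Lambda_i)\oplus\mathbb Z^{J_i})\otimes\mathbb Q\ \supset\ \Lambda_i\otimes\mathbb Q$$

are mutually orthogonal. As $\Lambda$ has corank one, two of these inclusions are equalities. But $\Lambda$ is primitive and has no vector of length one, so the two corresponding $J_i$ are empty. This contradicts (b).

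*Step 2: Some $\pi(\Lambda_i)$ is zero.* Take a base point $y\in\Pi$ with $\pi(y)=0$. Let $B_i$ be the set of non-zero values of $\pi$ obtained by changing only $x_i$. These sets consist of roots, and by (a) their union spans $E_8\otimes\mathbb Q$. For $\beta_i\in B_i$ and $\beta_j\in B_j$ with $i\ne j$, the sum $\beta_i+\beta_j$ is a root or zero, so $\beta_i\cdot\beta_j\le-1$. If all three sets were non-empty, this would force $\beta_1+\beta_2+\beta_3=0$ for every choice. Each $B_i$ would then be a single root, and they could not span. We may therefore assume that $\pi(\Lambda_3)=0$.

*Step 3: A second $\pi(\Lambda_i)$ is zero.* Fix a root point $y(x_1^*,x_2^*,x_3^*)$. For any index $i$ with $\pi(\Lambda_i)=0$, define the *offset* $o_i(y)\in\mathbb Z^{J_i}$ to be the $J_i$-part of $\sum_{j\ne i}(x_j-x_j^*)$.

Changing $x_i$ takes root points to root points. So the $J_i$-part of $y$ is $o_i(y)+\gamma(x_i)$, where $\gamma(x_i)$ has coordinates $\pm\frac12$. Each coordinate of $\gamma$ takes both values as $x_i$ varies. The coordinates of $y$ outside $J_i$ do not depend on $x_i$, so neither does the contribution of $J_i$ to the height.

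It follows that if $o_i(y)\ne0$, then $J_i$ contributes the whole height. In that case

$$\pi(y)=0,\qquad z_j=\pm\tfrac12\ \text{ for } j\notin J_i,\qquad |o_i(y)|^2\ge2 . \tag{6}$$

The last inequality holds because an offset of length one would contribute no height for some value of $x_i$.

Moreover, $o_i$ is not identically zero. If it were, the hyperplane $\Lambda\otimes\mathbb Q$ would be the sum of its intersections with $\mathbb Q^{J_i}$ and with the orthogonal complement, so it would contain one of these two spaces. Then $\Lambda$ would contain either a vector of length one or $E_8$. The latter is impossible because $\Lambda$ embeds in a diagonal lattice.

Now choose the base point $y$ of Step 2 with $o_3(y)\neq0$. Suppose that changing $x_1$ gives a root point with $\pi=\beta_1$, and that changing $x_2$ gives one with $\pi=\beta_2$. The offset $o_3$ vanishes at both, so it equals $-o_3(y)$ when both changes are made. By Equation 6, $\beta_1+\beta_2=0$. Once more $B_1$ and $B_2$ would be single roots. So one of them is empty, and we may assume that $\pi(\Lambda_2)=0$.

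*Step 4: The remaining factor.* The points $y(x_1^*,x_2,x_3)$ are all root points, so $J_2$ and $J_3$ are disjoint. Hence $\pi$, $o_2$, $o_3$, and the vector $\zeta$ of coordinates outside $J_2\cup J_3$, all depend only on the leg $p$ with $x_1=x_p$. Up to a translation,

$$x_p=(\pi(p),\,o_2(p),\,o_3(p),\,\zeta(p)).$$

If one of the first three entries is non-zero, then the other two vanish, and $\zeta(p)$ is a vertex of the cube with coordinates $\pm\frac12$. Note that $(\zeta'-\zeta)\cdot(\zeta''-\zeta)\ge0$ for any three vertices of a cube.

Choose legs $p$ and $q$ with $o_2(p)\ne0$ and $o_3(q)\ne0$. For any leg $r$ with $\pi(r)\neq0$, we find

$$\begin{aligned}(x_p-x_r)\cdot(x_q-x_r)&\ge|\pi(r)|^2=2,\\ (x_q-x_p)\cdot(x_r-x_p)&\ge|o_2(p)|^2\ge2,\\ (x_p-x_q)\cdot(x_r-x_q)&\ge|o_3(q)|^2\ge2 .\end{aligned}$$

By Equation 4, the median of the three feet is none of them. So the resolution graph has a central vertex, and the three feet lie on different branches. In particular, all legs with $\pi\ne0$ have their feet on one branch, which does not carry $p$.

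Let $r\neq r'$ be two such legs, with the foot of $r$ no farther from the center than that of $r'$. The foot of $r$ is then the median for $p,r,r'$, and

$$1=(x_p-x_r)\cdot(x_{r'}-x_r)\ \ge\ 2-\pi(r)\cdot\pi(r').$$

So any two distinct roots among the $\pi(r)$ have inner product one, and these roots are linearly independent. They generate $\pi(\Lambda)$, so there are eight of them, and their Gram matrix has determinant nine. Thus $\pi(\Lambda)$ has index three in $E_8$, contradicting (a). □

**Proof of Theorem 3.** Suppose that $X$ has more than three singular points. By Theorem 2 and Proposition 7.0.1, it has one $E_8$ point and exactly three others, each of them minimal or intermediate. If all three were minimal, Lemma 6.0.3 would contradict Proposition 9.0.1. □

## 10. Examples

A weighted projective plane whose weights are pairwise relatively prime and greater than one has three singular points and simply connected smooth locus. So the bound in Theorem 2 is sharp. Here $L=\mathcal O(1)$ has no sections, and $\chi(L)=\chi(L^{-1})=0$, as Corollary 5.0.2 predicts.

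The surface $\mathbb{CP}^2/I_m$ has one point of type $I_m$ and cyclic points of orders $2$, $3$ and $5$. The fundamental group of its smooth locus is the alternating group of order $60$ ([15], Example 31; [9]). So the bound in Theorem 1 is sharp. For $m>1$, Equation 1 gives $\operatorname{ind}^-(L)\ge1$, and $\mathcal M$ cannot be compact. The energy $1/(120m)$ is exactly enough for one bubble at the icosahedral point, which leaves behind a non-trivial flat connection.

For $m=1$, the cyclic points are $\frac12(1,1)$, $\frac13(1,1)$ and $\frac15(1,1)$. The lattices $\Lambda_i$ are the root lattices of type $A$ and ranks $1$, $2$ and $4$, and $\Gamma$ has rank eight. If $\Gamma$ were diagonal, $\Pi$ would consist of vertices of a cube. The three lattices would then have disjoint supports, requiring at least ten coordinates. So $\Gamma=E_8$, and $\Pi$ is a set of thirty roots. Thus an $E_8$ point can occur together with three minimal points, and the hypothesis on the fundamental group in Theorem 3 is needed.
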